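\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts,hyperref,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Cone}{Cone}
\def\ground{\mathbf{k}}
\def\id{\operatorname{id}}
\def\op{\mathrm{op}}

\begin{document}
\begin{abstract}
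A dg algebra over a field is shown to be smooth if and only if it is a one-sided localization of a smashing localization of a finite cell dg algebra. Consequently, all smooth dg categories are generated from the ground field by gluing along perfect bimodules and homological epimorphisms. Examples show that the one-sided step cannot be omitted and that Drinfeld quotients cannot replace smashing localizations. The method also shows that a smooth dg algebra is of finite type whenever its homology algebra is of type $F_\infty$.
\end{abstract}
\title{Smooth dg categories as one-sided localizations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}
Smoothness is the basic finiteness condition of noncommutative algebraic geometry: a dg category is smooth if its diagonal bimodule is perfect. The condition is linear and often easy to verify, but it says nothing, on the face of it, about how the category is built. The stronger condition of being of \emph{finite type}, due to To\"en and Vaqui\'e \cite{TV}, is the opposite in this respect. A dg algebra of finite type is a homotopy retract of a finite cell algebra, and the results of Efimov \cite{Efimov, Wall} and Orlov \cite{Orlov} relate such algebras to exceptional collections and projective varieties. Many smooth algebras, such as the field $\ground(x)$, are not of finite type. It is known that smoothness is preserved by gluing along perfect bimodules \cite{LS} and by homological epimorphisms, that is, by smashing localizations \cite{Efimov}. One is thus led to ask whether these operations account for all smooth dg categories and, more optimistically, whether every smooth dg category is a localization of one of finite type.

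In this paper we show that the answer to the first question is yes and the answer to the second is no. The difference is made up by one-sided localization. Chuang and Lazarev \cite{CL} study the dg algebra $R/v$ obtained by killing a cycle $v$ in a dg algebra $R$, and prove that, in a pretriangulated dg category, killing a morphism amounts to inverting an adjacent morphism on one side. We use their construction with $v$ a map from a perfect $R$-bimodule to $R$.

Our main result, Theorem \ref{thm:main}, states that a dg algebra $A$ is smooth if and only if there are maps
\[
C\longrightarrow R\longrightarrow R/v\simeq A,
\]
where $C$ is a finite cell algebra, $C\to R$ is a homological epimorphism and $v$ is as above. One can arrange that $R\to A$ has a section up to homotopy. No connectivity, properness or finite generation is assumed. It follows that smooth dg categories form the smallest class that contains the ground field and is closed under gluing along perfect bimodules and smashing localization (Corollary \ref{cor:generation}). They are also precisely the retracts of smashing localizations of derived categories of smooth projective varieties (Corollary \ref{cor:geometric}).

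The theorem is sharp. We show in Theorem \ref{thm:examples} that, over any field, the second and third of the following inclusions are strict; for the first one this is seen from $\ground(x)$.
\[
\{\text{finite type}\}\subsetneq
\left\{\begin{matrix}\text{Drinfeld quotients}\\ \text{of finite type}\\ \text{dg categories}\end{matrix}\right\}\subsetneq
\left\{\begin{matrix}\text{smashing localizations}\\ \text{of finite type}\\ \text{dg categories}\end{matrix}\right\}\subsetneq
\{\text{smooth}\}.
\]
On the other hand, these distinctions disappear under a mild condition on homology. By Theorem \ref{thm:finite}, a smooth dg algebra $A$ is of finite type provided that the graded algebra $H_*(A)$ is finitely presented and has a resolution by finitely generated free bimodules. This holds, for instance, if $H_*(A)$ is finite over a finitely generated central subalgebra. The case of finite-dimensional $H_*(A)$ is the theorem of To\"en and Vaqui\'e that smooth and proper dg algebras are of finite type \cite[Corollary 2.13]{TV}.

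These results have antecedents in connective situations. A group of type $FP$ need not be finitely presented \cite{BB}, but it is a quotient of a finitely presented group by a perfect subgroup. A connective commutative ring spectrum with perfect cotangent complex and finitely presented $\pi_0$ is locally of finite presentation \cite[Theorem 7.4.3.18]{HA}. Both facts rest on a Hurewicz theorem, which is not available for unbounded dg algebras. We replace it by the observation that a certain localizing subcategory, defined by an approximation to the diagonal, is closed under products.

Section 2 collects background material. In Section 3 we describe the killing of a bimodule map and relate it to gluing and to retracts. The main theorem and its corollaries are proved in Section 4, and the criterion for finite type in Section 5. Section 6 contains the examples.

\subsection{Notation and conventions}
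We fix a field $\ground$. Complexes are homologically $\mathbb Z$-graded and $\Sigma$ is the suspension. We write $\Alg$ for the $\infty$-category of dg algebras up to quasi-isomorphism and $\Mor$ for that of small dg categories up to Morita equivalence; see \cite{Keller, Toen} for the terminology. The derived categories of left $\C$-modules and of $(\C,\D)$-bimodules are $D(\C)$ and $D(\C,\D)$, the dg category of perfect right modules is $\Perf\C$, and the diagonal bimodule is $\Delta_\C$. For a morphism $f$ in $\Mor$, restriction of scalars is denoted by $f^*$ and extension of scalars on bimodules by $f_!$. Tensor products and colimits are derived, except in explicit formulas for chain-level models. A \emph{Drinfeld quotient} of $\C$ is a dg category Morita equivalent to the quotient \cite{Drinfeld} of $\Perf\C$ by a set of objects. Finally, $\I$ is the dg category with two objects $O_1,O_2$, freely generated by a closed morphism $x:O_1\to O_2$ of degree zero.

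\section{Finite type dg categories and homological epimorphisms}
In this section we recall the facts that will be used later. A \emph{finite cell algebra} is a dg algebra $\ground\langle x_1,\dots,x_n\rangle$ with $dx_i\in\ground\langle x_1,\dots,x_{i-1}\rangle$. A dg algebra is of \emph{finite type} if it is a retract in $\Alg$ of a finite cell algebra, and a dg category is of finite type if it is Morita equivalent to such an algebra. Every dg algebra has a semifree model, and that model is a filtered union of finite cell subalgebras.

\begin{prop}\label{prop:recall}\leavevmode
\begin{enumerate}
\item The dg categories of finite type are the compact objects of $\Mor$. They are smooth, and their Drinfeld quotients by finitely many objects are of finite type.
\item If a dg algebra $A$ is a filtered colimit of dg algebras $A_\alpha$, then $\Perf A$ is the colimit of the $\Perf A_\alpha$. Thus every perfect $A$-module is extended from a perfect module over some $A_\alpha$, and a perfect $A_\alpha$-module whose extension to $A$ vanishes has vanishing extension to some $A_\beta$.
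\item Homotopy classes of maps of dg algebras $A\to R$ correspond bijectively to isomorphism classes of pairs $(M,\eta)$, where $M\in D(A,R)$ and $\eta:R\to M$ is an isomorphism in the derived category of right $R$-modules. Composition corresponds to restriction of scalars on the left and extension of scalars on the right.
\end{enumerate}
\end{prop}
For (1) and (2) see \cite[Section 2]{TV}, \cite{Keller} and \cite[Section 2]{Efimov}. Part (3) is the universal property of $R$ as the endomorphism algebra of the free right module of rank one, cf. \cite[Section 4.7.1]{HA}. We will also apply (2) to bimodules.

A morphism $f:\C\to\D$ in $\Mor$ is a \emph{homological epimorphism} if $f^*:D(\D)\to D(\C)$ is fully faithful or, equivalently, if the map $f_!\Delta_\C=\D\otimes_\C\D\to\Delta_\D$ is an isomorphism \cite[Section 3]{Efimov}. We then call $\D$ a \emph{smashing localization} of $\C$. Drinfeld quotients are examples, but there are others \cite{Smashing}.

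Given dg categories $\A,\B$ and a $(\B,\A)$-bimodule $M$, the \emph{gluing} $\Gamma(\A,\B;M)$ is the dg category containing $\A$ and $\B$ as disjoint full subcategories, with morphisms from $\A$ to $\B$ given by $M$ and only zero morphisms from $\B$ to $\A$. A module over it is a triple consisting of $X\in D(\A)$, $Y\in D(\B)$ and a map $M\otimes_\A X\to Y$. The functor $M\mapsto\Gamma(\A,\B;M)$, with values in dg categories under $\A\coprod\B$, is left Quillen; its right adjoint takes the bimodule of morphisms from $\A$ to $\B$.

\begin{lem}\label{lem:permanence}
Smoothness is preserved by gluing along perfect bimodules, by smashing localization and by passing to retracts in $\Mor$.
\end{lem}
\begin{proof}
The first claim is \cite[Theorem 3.24]{LS}. The second holds because $f_!$ preserves perfect bimodules. Given $f:\A\to\C$ and $g:\C\to\A$ with $gf\simeq\id$, the composite $\Delta_\A\cong g_!f_!\Delta_\A\to g_!\Delta_\C\to\Delta_\A$ is the identity, which proves the third.
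\end{proof}

The next lemma is a form of a result of Nicol\'as and Saor\'{\i}n \cite{NS}. Its accessibility hypothesis holds for any subcategory defined as the preimage of an accessible subcategory under a functor preserving filtered colimits \cite[Section 5.4.6]{HTT}, and this covers both of our applications.

\begin{lem}\label{lem:bilocalizing}
Let $C$ be a dg algebra and $\cL\subset D(C)$ an accessible full triangulated subcategory closed under products and coproducts. Then there is a homological epimorphism of dg algebras $C\to R$ such that $\cL$ is the essential image of $D(R)$. A map of dg algebras $C\to S$ with $S\in\cL$ factors through $R$ up to homotopy.
\end{lem}
\begin{proof}
By the adjoint functor theorem the inclusion of $\cL$ has a left adjoint $L$. Since the inclusion preserves coproducts, $LC$ is a compact generator of $\cL$. Put $R=\RHom_C(LC,LC)^{\op}$. The functor $L$ induces a map $C\to R$, and the equivalence $\cL\simeq D(R)$ identifies the inclusion with restriction along it. If $S\in\cL$, then $S\to R\otimes_CS$ is an isomorphism in $D(C,S)$, and Proposition \ref{prop:recall}(3) gives the required map $R\to S$.
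\end{proof}

Recall that $\C\to\D$ is an \emph{epimorphism} in $\Mor$ if $\Map(\D,\E)\to\Map(\C,\E)$ is an inclusion of connected components for every $\E$. Epimorphisms are stable under pushout, and if $f$ and $gf$ are epimorphisms then so is $g$. The following is the Morita version of \cite[Theorem 4.4]{Epi}.

\begin{lem}\label{lem:epi}
The epimorphisms of $\Mor$ are the homological epimorphisms.
\end{lem}
\begin{proof}
The space $\Map(\D,\E)$ is the maximal groupoid of a full subcategory of $D(\D,\E)$, see \cite{Toen}. For a homological epimorphism the restriction $D(\D,\E)\to D(\C,\E)$ is fully faithful, so it is an epimorphism. Conversely, let $f$ be an epimorphism and $Z\in D(\D)$. Regard $Z$ as a point of $\Map(\D,\E)$, where $\E$ is a small full dg category of complexes containing the values of $Z$. Taking $\pi_2$ at this point, we see that $H_1\RHom_\D(Z,Z)\to H_1\RHom_\C(f^*Z,f^*Z)$ is bijective. The choices $Z=X\oplus\Sigma^nY$ show that $f^*$ is fully faithful.
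\end{proof}

\section{Killing a map of bimodules}
In this section we extend the killing construction of \cite[Section 3]{CL} from cycles to maps of bimodules, and prove two properties of it. Let $R$ be a dg algebra and $v:E\to R$ a morphism in $D(R,R)$, represented by a map out of a cofibrant bimodule $E$.

\begin{defi}
The dg algebra $R/v$ is the tensor algebra $T_R(\Sigma E)$ with the differential extending that of $R$ and satisfying $d(\Sigma e)=v(e)-\Sigma(de)$ for $e\in E$. If $E$ is perfect, we call $R/v$ a \emph{one-sided localization} of $R$.
\end{defi}

\begin{rem}
Write $M_v=\Cone(v)$. A dg module over $R/v$ is the same as a dg $R$-module $X$ together with a left inverse of the map $X\to M_v\otimes_RX$, whence the name. If $E$ is free on one generator, then $v$ is a cycle of $R$ and $R/v=R\langle w\rangle$ with $dw=v$, as in \cite{CL}. The right localization $R\langle w,u\rangle$, $du=zw-1$, of \cite{CL} at a cycle $z$ is obtained from a bimodule $E$ with two generators.
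\end{rem}

It is shown in \cite[Section 6]{CL} that a Drinfeld quotient factors into two killings. In the other direction, a killing factors into a gluing and a Drinfeld quotient. This is a twisted form of the familiar presentation of a free algebra as a localization of a Kronecker quiver.

\begin{prop}\label{prop:glue}
The dg algebra $R/v$ is a Drinfeld quotient of $\Gamma(R,R;M_v)$ by one object.
\end{prop}
\begin{proof}
Abbreviate $\Gamma(R,R;M)$ to $\Gamma(M)$ and let $E'=\Cone(\id_E)$. Since $M_v$ is the pushout of $R\leftarrow E\to E'$, we have
\[
\Gamma(M_v)=\Gamma(R)\coprod_{\Gamma(E)}\Gamma(E').
\]
The functor $\Gamma(E)\to\Gamma(E')$ is a cofibration, and dg categories over a field form a left proper model category, so pushouts along it are homotopy pushouts. Now $\Gamma(R)=R\otimes\I$, and the projection $R\otimes\I\to R$ is the derived localization at the morphism $x$. Hence the derived localization of $\Gamma(M_v)$ at $x$ is $R\coprod_{\Gamma(E)}\Gamma(E')$, and this pushout is $R/v$. Up to Morita equivalence, localizing at $x$ is the same as taking the Drinfeld quotient by its cone, cf. \cite[Section 6]{CL}.
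\end{proof}

The second property is that a retraction is always a single killing.

\begin{prop}\label{prop:retract}
Let $\sigma:A\to R$ and $\pi:R\to A$ be maps in $\Alg$ with $\pi\sigma\simeq\id$. Let $K$ be the homotopy fibre of $\pi$ and $v:K\otimes_AR\to R$ the multiplication map. Then $R/v\simeq A$. If $R$ is smooth, then $K\otimes_AR$ is a perfect $R$-bimodule.
\end{prop}
\begin{proof}
We may take $A$ cofibrant and $\pi$ surjective, and then, by homotopy lifting, assume that $\pi\sigma=\id$. After factoring $\sigma$, we may also assume that $R$ is a semifree extension of $A$. Then $R=A\oplus K$, and $K=\ker\pi$ is cofibrant as a right $A$-module. Therefore the ordinary tensor product $E=K\otimes_AR$ computes the derived one and is cofibrant as a right $R$-module. It follows that replacing $E$ by a cofibrant bimodule does not change its tensor powers over $R$ up to quasi-isomorphism. Filtering by tensor length, we see that $R/v$ may be computed with $E$ itself. Thus
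\[
R/v\simeq\bigoplus_{n\geq0}(\Sigma K)^{\otimes_An}\otimes_AR,
\]
where the differential is the internal one plus the alternating sum of the products of adjacent factors. This is the normalized bar resolution, relative to $A$, of the right $R$-module $A$. So the map of dg algebras $R/v\to A$ that extends $\pi$ and vanishes on $\Sigma E$ is a quasi-isomorphism.

If $R$ is smooth then so is $A$, by Lemma \ref{lem:permanence}. In the triangle $K\otimes_AR\to R\otimes_AR\to A\otimes_AR$ the middle term is $\sigma_!\Delta_A$. The last term is obtained from $\Delta_R$ by extending scalars on the right along $\sigma\pi$. Both are perfect, and hence so is the first term.
\end{proof}

\section{The structure of smooth dg categories}
In this section we prove the main theorem. The diagonal of a smooth dg category is built from finitely many representable bimodules, and the objects occurring in them generate its derived category. So a smooth dg category is Morita equivalent to a dg algebra, and it suffices to treat algebras. We begin by approximating the diagonal.

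\begin{lem}\label{lem:approx}
Let $A$ be a smooth dg algebra, written as a filtered union of finite cell subalgebras, which we call stages.
\begin{enumerate}
\item There are a stage $B$ and a perfect $B$-bimodule $P$ such that, for $Q:=A\otimes_BP$, there is an isomorphism $\theta:A\to Q\otimes_BA$ in $D(A,A)$.
\item For every stage $B'\supset B$ there are a stage $C\supset B'$ and a morphism $\eta:C\to Q\otimes_BC$ in $D(B',C)$ such that $\eta\otimes_CA=\theta$ in $D(B',A)$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Proposition \ref{prop:recall}(2) applied to the perfect bimodule $\Delta_A$. For (2), note that
\[
\Hom_{D(B',C)}(C,Q\otimes_BC)\cong\Hom_{D(B',B')}(B',Q\otimes_BC)
\]
for any dg algebra $C$ under $B'$. As $B'$ is smooth, the right hand side commutes with filtered colimits in $C$. So the element $\theta$ of this group for $C=A$ comes from some stage.
\end{proof}

\begin{theorem}\label{thm:main}
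The following conditions on a dg algebra $A$ are equivalent.
\begin{enumerate}
\item $A$ is smooth.
\item There are a finite cell algebra $C$ and a homological epimorphism of dg algebras $C\to R$ such that $A$ is a retract of $R$ in $\Alg$.
\item For some such $C\to R$, the algebra $A$ is quasi-isomorphic to a one-sided localization $R/v$.
\item For some such $C\to R$ and some perfect $R$-bimodule $M$, the algebra $A$ is a Drinfeld quotient of $\Gamma(R,R;M)$ by one object.
\end{enumerate}
\end{theorem}
\begin{proof}
Any $R$ as in the statement is smooth. So (2) implies (3) by Proposition \ref{prop:retract}, (3) implies (4) by Proposition \ref{prop:glue}, and (4) implies (1) by Lemma \ref{lem:permanence}.

Suppose that $A$ is smooth. We may assume that it is semifree. Choose $B$, $Q$, $\theta$, $C$ and $\eta$ as in Lemma \ref{lem:approx}, with $B'=B$. For $X\in D(C)$, tensoring with $\eta$ gives a natural morphism
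\[
\eta_X:X\longrightarrow Q\otimes_BX
\]
in $D(B)$. Let $\cL\subset D(C)$ consist of those $X$ for which $\eta_X$ is an isomorphism. It is the kernel of the functor $\Cone(\eta)\otimes_C-$, so it is accessible, triangulated and closed under coproducts. It contains $A$, because $\eta_A=\theta$.

We claim that $\cL$ is closed under products. For a family of $B$-modules $X_i$, consider the canonical map
\begin{equation}\label{eq:products}
Q\otimes_B\prod_iX_i\longrightarrow\prod_iQ\otimes_BX_i.
\end{equation}
It is an isomorphism whenever the $X_i$ are restrictions of $A$-modules. Indeed, restriction preserves products, and $\theta$ identifies the composite of restriction with $Q\otimes_B-$ with the identity functor of $D(A)$. Now let $X_i\in\cL$. Then $\eta_{X_i}$ identifies the $B$-module $X_i$ with the restriction of the $A$-module $Q\otimes_BX_i$. Since (\ref{eq:products}) depends only on the underlying $B$-modules, it is an isomorphism for this family as well. Its composite with $\eta_{\prod X_i}$ is the isomorphism $\prod\eta_{X_i}$. Therefore $\prod X_i\in\cL$, as claimed.

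By Lemma \ref{lem:bilocalizing}, the subcategory $\cL$ corresponds to a homological epimorphism $C\to R$, and the inclusion $C\to A$ extends to a map $\pi:R\to A$. Since $R\in\cL$, the morphism
\[
\eta_R=\eta\otimes_CR:R\longrightarrow Q\otimes_BR
\]
is an isomorphism of right $R$-modules. Its target is an $(A,R)$-bimodule, so by Proposition \ref{prop:recall}(3) the pair $(Q\otimes_BR,\eta_R)$ determines a map $\sigma:A\to R$. The composite $\pi\sigma$ corresponds to the pair $(Q\otimes_BA,\theta)$. As $\theta$ is an isomorphism of $A$-bimodules, this pair is isomorphic to $(A,\id)$. Hence $\pi\sigma\simeq\id$, and (2) holds.
\end{proof}

The theorem yields a converse to Lemma \ref{lem:permanence}.

\begin{cor}\label{cor:generation}
Smooth dg categories form the smallest Morita invariant class of dg categories that contains $\ground$ and is closed under gluing along perfect bimodules and smashing localization.
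\end{cor}
\begin{proof}
The smallest such class consists of smooth dg categories by Lemma \ref{lem:permanence}. By Proposition \ref{prop:glue}, the dg algebras in it are closed under one-sided localization. A finite cell algebra is obtained from $\ground$ by killing finitely many cycles in turn, so it lies in the class. By Theorem \ref{thm:main}(3), so does every smooth dg algebra.
\end{proof}

\begin{cor}\label{cor:geometric}
A dg category is smooth if and only if it is a retract in $\Mor$ of a smashing localization of the dg category $\Perf X$ of perfect complexes on a smooth projective variety $X$.
\end{cor}
\begin{proof}
By a theorem of Efimov \cite{Wall}, a finite cell algebra is a Drinfeld quotient of a proper pretriangulated dg category with a full exceptional collection. By a theorem of Orlov \cite[Theorem 5.8]{Orlov}, the latter is an admissible subcategory, and hence also a Drinfeld quotient, of $\Perf X$ for a smooth projective $X$. So the condition is necessary by Theorem \ref{thm:main}(2). It is sufficient by Lemma \ref{lem:permanence}.
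\end{proof}

We also obtain a bound on the size of a smooth dg algebra; it is attained by $\ground(x)$. The argument imitates the use of Isbell's zigzags for epimorphisms of rings.

\begin{cor}
If $A$ is a smooth dg algebra, then $\dim H_*(A)\leq\max(|\ground|,\aleph_0)$. In particular, the Morita equivalence classes of smooth dg categories form a set.
\end{cor}
\begin{proof}
It suffices to bound $H_*(R)$ for a homological epimorphism $C\to R$ with $C$ finite cell. Let $Y_\infty$ be a semifree resolution of the left $C$-module $R$. Given a homogeneous class $r\in H_*(R)$, choose cycles $y_1,y\in Y_\infty$ representing $1$ and $r$. Since $R\otimes_CY_\infty\to R$ is a quasi-isomorphism, the equality $r\otimes y_1=1\otimes y$ holds in $H_*(R\otimes_CY_\infty)$. It then holds in $H_*(R\otimes_CY)$ for some finite semifree submodule $Y$ containing $y_1$ and $y$. The map $R\to R\otimes_CY$ given by $y_1$ has a left inverse in $D(R)$, so this equality determines $r$ from the isomorphism class of the triple $(Y,y_1,y)$. There are at most $\max(|\ground|,\aleph_0)$ such classes.
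\end{proof}

\section{A criterion for finite type}
In this section we give a condition on $H_*(A)$ under which one can take $R=C$ in Theorem \ref{thm:main}.

\begin{defi}
A graded algebra $H$ is of \emph{type $F_\infty$} if it is finitely presented and the bimodule $H$ has a resolution, possibly infinite, by finitely generated graded free bimodules.
\end{defi}

Any finitely presented $H$ with $H\otimes H^{\op}$ Noetherian is of type $F_\infty$. This includes the algebras that are finite modules over a finitely generated graded central subalgebra.

\begin{theorem}\label{thm:finite}
A smooth dg algebra $A$ such that $H_*(A)$ is of type $F_\infty$ is of finite type.
\end{theorem}

We need the associative version of the filtered model of Halperin and Stasheff \cite{HS}. Since our algebras are unbounded, we recall its construction.

\begin{lem}\label{lem:model}
Let $A$ be a dg algebra with $H=H_*(A)$ of type $F_\infty$. Then $A$ is quasi-isomorphic to a dg algebra $T=T(V_0\oplus V_1\oplus\cdots)$ with the following properties, where $V_p$ is given weight $p$ and $F_q$ is the span of the monomials of weight at most $q$.
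\begin{enumerate}
\item Each $V_p$ is finite-dimensional and $dV_p\subset F_{p-1}$.
\item The projections $T/F_q\to T/F_{q+1}$, $q\geq0$, are zero on homology.
\end{enumerate}
\end{lem}
\begin{proof}
We first construct a resolution $\epsilon:(T,\partial)\to H$, with $\partial$ lowering weight by exactly one. A finite presentation of $H$ provides $V_0$ and $V_1$. Suppose that $p\geq1$ and that $T'=T(V_{\leq p})$ has homology $H$ in weight $0$ and none in weights $1,\dots,p-1$. Let $Z$ be its homology in weight $p$. Let $\Omega$ be the fibre of $H\otimes_{T'}H\to H$. As an $(H,T')$-bimodule it is $H\otimes_{T'}\Cone(T'\to H)$, so its homology vanishes in weights at most $p$ and is the $H$-bimodule $Z$ in weight $p+1$. Since $T'$ is finite cell, $H\otimes_{T'}H$ is a finite complex of finitely generated free $H$-bimodules. By the hypothesis on $H$, the complex $\Omega$ therefore has a bounded below resolution by finitely generated free bimodules, and so $Z$ is finitely generated. We let $V_{p+1}$ kill a finite set of generators of $Z$ and continue.

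Next we construct a differential $d$ on $T$ with $(d-\partial)V_p\subset F_{p-2}$, and a map of dg algebras $\rho:(T,d)\to A$ with $[\rho z]=\epsilon z$ for $z\in F_0$. On $V_0$ and $V_1$ we take $d=\partial$, and the choice of $\rho$ is evident. Suppose that $d$ and $\rho$ are defined on $V_{\leq p}$, where $p\geq 1$. Then the following holds for $0\leq q<p$.
\begin{quote}
$(*)$ Every $d$-cycle $z\in F_q$ has the form $z_0+dy$ with $z_0\in F_0$ and $y\in F_{q+1}$. If $\rho z$ is a boundary, one can take $z_0=0$.
\end{quote}
Indeed, the top component of $z$ is a $\partial$-cycle. If its weight is positive, it is a $\partial$-boundary and can be removed by subtracting a $d$-boundary; repeating this gives $z_0$. If $\rho z$ is a boundary, then $\epsilon z_0=0$ and so $z_0\in dF_1$.

Now let $w$ be a basis element of $V_{p+1}$. The cycle $d\partial w=(d-\partial)\partial w$ lies in $F_{p-2}$ and its image under $\rho$ is a boundary. By $(*)$ it equals $dy$ for some $y\in F_{p-1}$, with $y=0$ if $p=1$. Choose $z_0\in F_0$ with $\epsilon z_0=[\rho(\partial w-y)]$, put $dw=\partial w-y-z_0$, and let $\rho w$ be an element bounding $\rho(dw)$. This completes the induction.

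In the end $(*)$ holds for all $q$, so $\rho$ is a quasi-isomorphism. For (2), let $w\in T$ satisfy $dw\in F_q$. By $(*)$ we have $dw=dy$ with $y\in F_{q+1}$, and the cycle $w-y$ is homologous to an element of $F_0$. So $w$ is a boundary modulo $F_{q+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
We may assume that $A=T$ is as in Lemma \ref{lem:model}. Apply Lemma \ref{lem:approx}(1) with the stages $T(V_{\leq n})$ to obtain $B$, $P$, $Q$ and $\theta$. We claim that for some stage $B'\supset B$ the natural map
\[
j:Q':=B'\otimes_BP\longrightarrow A\otimes_BP=Q
\]
has a section in the derived category of right $B$-modules.

The claim passes to direct summands, so in proving it we may assume that $P$ is semifree on generators $u_1,\dots,u_r$. Choose $c$ such that $du_i\in\sum_{l<i}(F_c\cap B)u_lB$ for all $i$. Then
\[
L_q:=\bigoplus_iF_{q+(r-i)c}\,u_iB\ \subset\ \bigoplus_iAu_iB=Q
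\]
is a dg right $B$-submodule. The quotient $Q/L_q$ has a filtration of length $r$ whose subquotients are shifts of $(A/F_{q+(r-i)c})\otimes B$. Since $\ground$ is a field, Lemma \ref{lem:model}(2) shows that $Q/L_q\to Q/L_{q+1}$ is null-homotopic on each subquotient. A composite of $r$ filtered maps with this property vanishes in the derived category, by induction on $r$. Hence $Q\to Q/L_0\to Q/L_r$ is zero, and so $L_r\to Q$ has a section. Any stage $B'\supset B$ containing $F_{r+rc}$ satisfies $L_r\subset Q'$, and the claim follows.

Now take $C\supset B'$ and $\eta$ as in Lemma \ref{lem:approx}(2). For stages $C'\supset C$, consider the maps
\[
\Hom_{D(B',B)}(Q',C')\longrightarrow\Hom_{D(B',B)}(Q',Q\otimes_BC')
\]
induced by $\eta_{C'}=\eta\otimes_CC'$. Since $Q'$ is a perfect $(B',B)$-bimodule and $\theta$ is an isomorphism, their colimit is bijective. So for some $C'$ the morphism $Q'\to Q\to Q\otimes_BC'$ lies in the image. This means that $j\otimes_BC'$ factors through $\eta_{C'}$. By the claim, $Q\otimes_BC'$ is then a direct summand of the right $C'$-module $C'$.

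It follows that $\Cone(\eta_{C'})$ is a perfect right $C'$-module. Its extension to $A$ vanishes, so after enlarging $C'$ we may assume that $\eta_{C'}$ is an isomorphism. As in the proof of Theorem \ref{thm:main}, the pair $(Q\otimes_BC',\eta_{C'})$ then defines a homotopy section of $C'\to A$.
\end{proof}

\begin{rem}
Finite generation of $H_*(A)$ is not sufficient. The group algebra of a group of type $FP$ that is not finitely presented \cite{BB} is smooth and finitely generated, but not of finite type.
\end{rem}

\section{Smooth dg algebras that are not localizations}
In this section we show that Theorem \ref{thm:main} cannot be simplified. The starting point is a finitely presented algebra with an idempotent ideal whose finitely generated subideals act nilpotently on a suitable module.

Let $\Pi$ be the algebra generated by an invertible element $u$ and elements $q,a,b,t$, subject to the relations
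\begin{gather*}
uq=qu,\qquad ua=qau,\qquad ut=t^2u,\qquad tq=qt,\qquad ta=at,\\
ab=ba,\qquad (a-1)b(a-1)=a-1.
\end{gather*}
Put $e=1-b(a-1)$. For $n\geq0$, put $t_n=u^{-n}tu^n$ and $s_n=et_n$, and let $J_n$ be the ideal generated by $s_n$.

\begin{rem}
Idempotent ideals generated by iterated roots underlie Keller's counterexample to the generalized smashing conjecture \cite{Smashing}. The relation $ut=t^2u$, which produces such roots from finitely many generators, is used by Frolov \cite{Frolov} to construct a smooth dualizable category that is not compactly generated. There the roots are conjugate and so all generate the same ideal. The purpose of $e$ is to make the ideals $J_n$ grow.
\end{rem}

\begin{lem}\label{lem:algebra}
We have $J_n\subset J_{n+1}^2$, so that $J=\bigcup_nJ_n$ is an idempotent ideal. There is a $\Pi$-module $U$ such that $s_0U\neq0$, while for every $n$ some power of $J_n$ annihilates $U$.
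\end{lem}
\begin{proof}
The last two relations give $(a-1)e=e(a-1)=0$, whence $e^2=e$. An element $y$ commuting with $a$ commutes with $e$, because
\[
(1-e)ye=by(a-1)e=0,\qquad ey(1-e)=e(a-1)yb=0.
\]
Since $t$ commutes with $u^nau^{-n}=q^na$, the element $t_n$ commutes with $a$, and hence with $e$. As $t_{n+1}^2=t_n$, we get $s_{n+1}^2=s_n$, which proves the first statement.

Let $\lambda$ be an indeterminate and $W=\ground(\lambda)[z,z^{1/2},z^{1/4},\dots]/(z^2)$. On the free $W$-module $U$ with basis $m_i$, $i\in\mathbb Z$, define $W$-linear operators by
\[
um_i=m_{i-1},\qquad qm_i=\lambda m_i,\qquad am_i=\lambda^im_i,\qquad tm_i=z^{2^i}m_i,
\]
together with $bm_0=0$ and $bm_i=(\lambda^i-1)^{-1}m_i$ for $i\neq0$. These satisfy the relations of $\Pi$. The element $e$ acts as the projection onto $Wm_0$, and $s_n$ acts as $z^{1/2^n}e$. Thus $s_0m_0=zm_0\neq0$. Moreover $J_nU\subset z^{1/2^n}U$, so the $2^{n+1}$-th power of $J_n$ annihilates $U$.
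\end{proof}

Let $B$ be the finite cell algebra with generators in degrees $0$ and $1$ associated with a finite presentation of $\Pi$, so that $H_0(B)=\Pi$. Consider the subcategory
\[
\cL=\{X\in D(B):J\cdot H_*(X)=0\}.
\]
It is accessible and closed under products and coproducts. It is triangulated because $J=J^2$. Let $B\to R$ be the homological epimorphism provided by Lemma \ref{lem:bilocalizing}; this is the derived quotient by an idempotent ideal, as in \cite{HeS}. Choose a cycle $s\in B$ representing $s_0$, and let $\Lambda=B/s$ be the finite cell algebra obtained by killing it. Since $R\in\cL$, the image of $s$ in $R$ is a boundary. So $B\to R$ extends to a map
\[
\phi:\Lambda\longrightarrow R.
\]
Although $B\to R$ is a homological epimorphism, no finite extension of $\Lambda$ regains this property.

\begin{prop}\label{prop:nofactor}
The map $\phi$ has no factorization $\Lambda\to\C\to R$ in $\Mor$ in which $\C$ is of finite type and $\C\to R$ is a homological epimorphism.
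\end{prop}
\begin{proof}
Suppose that there is one, and let $f$ be the composite $B\to\Lambda\to\C$. The $\C$-bimodule
\[
\Omega=\Cone(f_!\Delta_B\to\Delta_\C)
\]
is perfect, since $B$ and $\C$ are smooth. Its extension to $R$ is the cone of $R\otimes_BR\to R\otimes_\C R$, which is zero because both terms map isomorphically to $R$.

Put $S_n=\Pi/J_n$ and $S=\Pi/J$, so that $S$ is the colimit of the $S_n$. Since $S\in\cL$, the projection $B\to S$ factors through $R$, and we obtain a morphism $\C\to S$ along which $\Omega$ extends to zero. By Proposition \ref{prop:recall}(1) and (2), for large $n$ it lifts to a morphism $g:\C\to S_n$ such that $gf$ is homotopic to the projection $B\to S_n$ and $g_!\Omega=0$.

For $X,Y\in D(S_n)$, the fibre of the map
\[
\RHom_\C(g^*X,g^*Y)\longrightarrow\RHom_B(f^*g^*X,f^*g^*Y)
\]
is the derived complex of $\C$-bimodule maps from $\Omega$ to $\Hom_\ground(g^*X,g^*Y)$. By adjunction this is the derived complex of $S_n$-bimodule maps from $g_!\Omega$ to $\Hom_\ground(X,Y)$, so it vanishes. Consequently $f^*$ is fully faithful on the triangulated subcategory of $D(\C)$ generated by the modules $g^*X$. The essential image of this subcategory in $D(B)$ is therefore closed under extensions, and it contains all $S_n$-modules.

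The module $U$ of Lemma \ref{lem:algebra} has a finite filtration by the submodules $J_n^iU$, whose subquotients are $S_n$-modules. So $U$ lies in the essential image of $f^*$. In particular, it is isomorphic in $D(B)$ to the restriction of a $\Lambda$-module. Since $s$ is a boundary in $\Lambda$, this forces $s_0U=0$, a contradiction.
\end{proof}

To turn this statement about a map into one about a single dg category, we pass to the mapping cylinder
\[
\A=\Gamma(\Lambda,R;R),
\]
where $R$ is an $(R,\Lambda)$-bimodule via $\phi$. It is Morita equivalent to the dg algebra $\left(\begin{smallmatrix}R&R\\0&\Lambda\end{smallmatrix}\right)$. The gluing bimodule is $R\otimes_\Lambda\Delta_\Lambda$, which is perfect. So $\A$ is smooth by Lemma \ref{lem:permanence}.

\begin{theorem}\label{thm:examples}
Over any field, the following hold.
\begin{enumerate}
\item The dg algebra $R$ is a smashing localization of a finite cell algebra, but it is not a Drinfeld quotient of any dg category of finite type.
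\item The dg category $\A$ is smooth, but it is not a smashing localization of any dg category of finite type.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Suppose that $R$ is the Drinfeld quotient of a finite type dg category by a set of objects. Then $R$ is the filtered colimit in $\Mor$ of the quotients by finite subsets. Each of these is of finite type and maps to $R$ by a homological epimorphism. Since $\Lambda$ is compact, $\phi$ factors through one of them, contrary to Proposition \ref{prop:nofactor}.

(2) An $\A$-module is a triple $(X,Y,\alpha)$ with $X\in D(\Lambda)$, $Y\in D(R)$ and $\alpha:X\to\phi^*Y$. A module over $\A\otimes\I$ is a morphism of such triples. Define morphisms $r:\A\to\Lambda$ and $p:\A\otimes\I\to R$ in $\Mor$ by their restriction functors
\[
r^*X=(X,0,0),\qquad p^*Y=\bigl[(0,Y,0)\longrightarrow(\phi^*Y,Y,\id)\bigr].
\]
These are indeed morphisms in $\Mor$, since the corresponding bimodules take values in free right modules of rank at most one. The morphism $r$ is the Drinfeld quotient by the second object of $\A$.

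We check that $p$ is also a homological epimorphism. The functors $Y\mapsto(0,Y,0)$ and $Y\mapsto(\phi^*Y,Y,\id)$ are respectively left and right adjoint to the projection $(X,Y,\alpha)\mapsto Y$. The complex $\RHom(p^*Y,p^*Y')$ is the homotopy fibre product of the morphism complexes between the two sources and between the two targets, over the complex from the source of $p^*Y$ to the target of $p^*Y'$. By the adjunctions, the projection identifies each of these three complexes with $\RHom_R(Y,Y')$. So $p^*$ is fully faithful.

For any dg category $\C$, tensoring with the cone of $x$ in $\Perf\I$ gives a morphism $c_\C:\C\to\C\otimes\I$, natural in $\C$. Its restriction functor sends a morphism of $\C$-modules to its cone. The cone of $p^*Y$ is $(\phi^*Y,0,0)$, and therefore
\begin{equation}\label{eq:square}
p\circ c_\A\simeq\phi\circ r.
\end{equation}

Now suppose that $h:\C\to\A$ is a homological epimorphism with $\C$ of finite type. The dg category $\C\otimes\I$ is of finite type, since the right adjoint of $-\otimes\I$, which forms the dg category of arrows, preserves filtered colimits. Hence so is the pushout in $\Mor$
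\[
\C'=(\C\otimes\I)\coprod_{\C}\Lambda
\]
of $c_\C$ and $rh$. By (\ref{eq:square}) and the naturality of $c$, the morphisms $p\circ(h\otimes\id)$ and $\phi$ induce a morphism $\C'\to R$. We now use Lemma \ref{lem:epi}. The morphism $\C\otimes\I\to\C'$ is an epimorphism, being a pushout of the epimorphism $rh$. Its composite with $\C'\to R$ is the epimorphism $p\circ(h\otimes\id)$. So $\C'\to R$ is a homological epimorphism, and the factorization $\Lambda\to\C'\to R$ of $\phi$ contradicts Proposition \ref{prop:nofactor}.
\end{proof}

Part (2) says that the one-sided localization in Theorem \ref{thm:main} cannot be omitted. Part (1) implies that the smashing localization cannot be traded for Drinfeld quotients, however many are used.

\begin{cor}
Drinfeld quotients of finite type dg categories form a class closed under Drinfeld quotients and gluing along perfect bimodules. The dg algebras in this class are closed under one-sided localization and retracts in $\Alg$. In particular, Theorem \ref{thm:main} and Corollary \ref{cor:generation} become false if only Drinfeld quotients are allowed as smashing localizations.
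\end{cor}
\begin{proof}
A Drinfeld quotient of a Drinfeld quotient is again one. Let $\A_1,\A_2$ belong to the class and let $M$ be a perfect $(\A_2,\A_1)$-bimodule. Each $\A_i$ is a filtered colimit of finite type dg categories having $\A_i$ as a Drinfeld quotient. So $M$ is extended from a perfect bimodule $M'$ over two of these, say $\C_1$ and $\C_2$. The right adjoint of $\Gamma(\C_1,\C_2;-)$ preserves filtered colimits, so $\Gamma(\C_1,\C_2;M')$ is compact under $\C_1\coprod\C_2$ and thus of finite type. Its pushout along $\C_1\coprod\C_2\to\A_1\coprod\A_2$ is $\Gamma(\A_1,\A_2;M)$, which is therefore a Drinfeld quotient of it. The second statement now follows from Propositions \ref{prop:glue} and \ref{prop:retract}. The last one holds because the smooth dg algebra $R$ of Theorem \ref{thm:examples} is not in the class.
\end{proof}

\end{document}
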